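\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\bdy}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\GW}{\operatorname{GW}}
\newcommand{\wn}{\operatorname{wn}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\fs}{\omega_{\mathrm{FS}}}

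\title{Exotic monotone symplectic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a closed simply connected manifold can carry infinitely many monotone symplectic forms which are cohomologous and homotopic as nondegenerate two-forms, although no two of them are symplectomorphic or even deformation equivalent. Such manifolds exist in every sufficiently large even dimension.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A closed symplectic manifold $(M,\omega)$ is \emph{monotone} if $[\omega]=c_1(M,\omega)$ in real cohomology. In low dimensions this condition is extremely rigid. By work of Gromov, McDuff, Taubes and Ohta--Ono, every monotone four-manifold is symplectomorphic to a del Pezzo surface, so its smooth type determines its symplectic type (see \cite{Sal}). In any dimension there are only finitely many monotone K\"ahler manifolds up to symplectomorphism, by Moser's theorem and the boundedness of Fano manifolds \cite{KMM}. Finiteness also holds under suitable torus symmetry \cite{KSZ}. Without such hypotheses, the twistor spaces of Reznikov \cite{Rez} and Fine--Panov \cite{FP} give infinitely many monotone manifolds of dimension twelve, but these already differ in their fundamental groups.

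This leaves the uniqueness problem for monotone forms. Is a monotone form determined up to symplectomorphism by the smooth manifold and its cohomology class? Is it at least determined up to finitely many possibilities, as in the K\"ahler case? For general symplectic forms there are well-known failures of uniqueness due to McDuff \cite{McD}, Ruan \cite{Ruan} and Seidel \cite{Sei}, but their examples are not monotone. The closest monotone result that we know is due to Smith--Ward \cite{SW}. They find diffeomorphisms of Fano manifolds which act trivially on cohomology, preserve the almost complex structure up to homotopy, and are not homotopic to symplectomorphisms. The pulled back monotone forms are therefore not isotopic to the original one, but by construction they are symplectomorphic to it. We know of no earlier example of two cohomologous monotone forms which are not symplectomorphic.

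We answer both questions in the negative.

\begin{thm}\label{thm:main}
In every even dimension at least $152$, some closed simply connected manifold carries infinitely many cohomologous, pairwise non-symplectomorphic monotone symplectic forms.
\end{thm}

The form of our twist is modeled on a move in Murphy--Siegel's construction of subflexible Weinstein manifolds \cite{MS}, which builds on \cite{May,AS}. They replace a vanishing cycle $V$ of a Lefschetz fibration by $\tau_S^2V$, where $S$ is an auxiliary sphere in the fiber. In dimension six, smooth topology cannot see this move. It is essential that $S$ is not itself a vanishing cycle: the total space then has a cohomology class which is nonzero on $S$, and counts of holomorphic curves weighted by this class detect the exotic structure.

We apply a similar move inside a closed manifold. The Fano hypersurfaces of \cite{KKLL} can degenerate so as to become singular along a curve $Z$ of high genus. A symplectic smoothing is then monotone, and near $Z$ it is a fibration over $Z$ by Milnor fibers. Over one handle of $Z$ we insert the monodromy
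\[
\tau_{\tau_S^{2k}V}\circ\tau_V^{-1}.
\]
Our spheres have odd dimension, so squaring the twist does not by itself make the move smoothly invisible. We arrange this through the condition $S\cdot V=0$.

The main difficulty is to keep $S$ homologically alive. In an algebraic smoothing the Lefschetz hyperplane theorem kills all the homology of the Milnor fiber, and we cannot enlarge the fiber by handles as in \cite{MS}. Instead we use the other handles of $Z$ to recombine the vanishing cycles by pure braids, until two classes of the fiber survive. They come from cohomology with coefficients twisted by the primitive sixth roots of unity. A Gromov--Witten invariant with these two classes as insertions is then nonzero and, up to a bounded factor, divisible by $k$.

Call two symplectic manifolds \emph{deformation equivalent} if, after a diffeomorphism, their forms are joined by a path of symplectic forms. The precise result is as follows.

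\begin{thm}\label{thm:precise}
In every even dimension at least $152$ there are a closed simply connected manifold $M$ and symplectic forms $\omega_1,\omega_2,\dots$ on $M$ such that
\begin{itemize}
\item each $\omega_i$ is monotone
\item the $\omega_i$ are cohomologous, and homotopic through nondegenerate two-forms
\item $(M,\omega_i)$ and $(M,\omega_j)$ are not deformation equivalent for $i\neq j$.
\end{itemize}
\end{thm}

\begin{remark}
Several other ideas enter the proof. Braiding a multiple curve to produce symplectic submanifolds goes back to Fintushel--Stern \cite{FS} (see also \cite{ADK}). Using rational curves to recover four-dimensional information lost by higher-dimensional topology goes back to Ruan \cite{Ruan}. The information recovered here is the Johnson homomorphism \cite{Joh} of a simply intersecting pair map \cite{Chi}, which we compute directly. That Fano manifolds can remember the Torelli group symplectically was shown by Smith \cite{Smi}.
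\end{remark}

\begin{remark}
We have not tried to minimize the dimension. Our manifolds are not diffeomorphic to Fano manifolds (see Remark \ref{rem:last}), and we do not settle the uniqueness problem for those.
\end{remark}

The necessary facts about Milnor fibers, colorings and the Cayley trick are collected in \S\ref{sec:background}. In \S\ref{sec:curves} we compute the relevant Gromov--Witten invariant in terms of the cup product of a four-manifold. The examples are constructed in \S\ref{sec:recombination}, and \S\ref{sec:applications} contains the proof of Theorem \ref{thm:precise}. Cohomology is integral unless otherwise indicated, and $r\geq 38$ is a fixed integer.

\section{Background}\label{sec:background}

\subsection{Milnor fibers and their suspensions}\label{subsec:milnor}

Let $\calQ$ be the affine space of polynomials
\[
Q(y,w)=y^6-w^{30}+\sum_{5i+j<30}a_{ij}\,y^iw^j,
\]
and let $\calD\subset\calQ$ consist of those whose zero set contains a critical point. The group $\C^*$ acts by $Q^\e(y,w)=\e^{30}Q(\e^{-5}y,\e^{-1}w)$, and $Q^\e\to y^6-w^{30}$ as $\e\to0$. For $Q$ in a compact convex subset of $\calQ$ and $\e>0$ small, the hypersurfaces
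\[
\{Q^\e(y,w)=0\}\subset\C^2,\qquad
\{Q^\e(y,w)+\eta\cdot v=0\}\subset\C^2\times\C^{r-1}_v\times\C^{r-1}_\eta
\]
are transverse to the boundary of a fixed ball about the origin. We denote their intersections with the ball by $F_Q$ and $\wt F_Q$. For $Q\notin\calD$ these are the Milnor fibers $F$ and $\wt F$ of $y^6-w^{30}$ and of its suspension. The surface $F$ has genus $70$ and six boundary components, while $\wt F$ is simply connected of dimension $4r-2$.

The boundaries form trivial bundles over any such convex set. Hence a loop in $\calQ\setminus\calD$ has monodromies in $\pi_0\Diff(F,\bdy F)$ and $\pi_0\Diff(\wt F,\bdy\wt F)$. For a meridian of $\calD$ these are the Dehn twists along a curve $V\subset F$ and a sphere $\wt V\subset\wt F$, its vanishing cycles. Since we have added an even number of variables, any two meridians satisfy
\begin{equation}\label{eq:suspension}
\wt S\cdot\wt V=\pm S\cdot V
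\end{equation}
(see \cite[Chapter 2]{AGV}).

The Hamiltonian vector field of $Q^\e$ frames $F$, and so assigns a winding number $\wn(c)\in\Z$ to each oriented simple closed curve. We have $\wn(\tau_c\,c')=\wn(c')\pm(c\cdot c')\wn(c)$. If two disjoint curves are summed along a band attached to their left sides, the result has winding number $\wn(c)+\wn(c')\pm1$, with a universal sign \cite{HJ}.

\begin{thm}[Portilla Cuadrado--Salter \cite{PS}]\label{thm:PS}
Consider an isolated plane curve singularity, not of type $A$ or $D$, whose Milnor fiber has genus at least $5$. A nonseparating simple closed curve in the Milnor fiber is a vanishing cycle if and only if its winding number is zero.
\end{thm}

This theorem refers to the versal deformation. In our case the vanishing cycles are also realized by meridians in $\calQ\setminus\calD$. Indeed, $\calQ$ contains the line of level sets of a Morsification by linear terms, and the meridians in that line generate the fundamental group of the complement of the versal discriminant.

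\subsection{Braids and colorings}\label{subsec:colorings}

Let $P$ be a monic polynomial of degree $30$ with simple roots. The space of these has fundamental group $B_{30}$, and rotating the roots once gives the full twist $\Delta^2$. For $Q=y^6-P(w)$, the surface $F$ is a cyclic cover of a disk $D$, branched at the roots, with deck group $\mu_6$.

Let $t\neq1$ be a sixth root of unity. A \emph{$t$-coloring} is a vector $\kappa\in\C^{30}$, regarded as the homomorphism which sends the $i$th generator of $\pi_1(D\setminus\text{roots})$ to the affine map $z\mapsto\kappa_i+t(z-\kappa_i)$. The base point lies on $\bdy D$. Braids act linearly on colorings, from the left, with $\sigma_i$ acting on positions $i,i+1$ by
\[
(x,x')\longmapsto\big(x',\,x'+t(x-x')\big).
\]
Colorings are the same as $1$-cocycles with coefficients twisted by $t$, and the constant colorings are the coboundaries. Decomposing under $\mu_6$ therefore gives equivariant identifications
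\begin{equation}\label{eq:colorings}
H^1(F;\C)=\bigoplus_t\frac{\{t\text{-colorings}\}}{\{\text{constants}\}},\qquad
H^1(F,\bdy F;\C)=\bigoplus_t\{t\text{-colorings trivial on }\bdy D\}.
\end{equation}

A \emph{half twist} is a conjugate of $\sigma_1$. It is supported in a disk containing two roots, and we call the preimage of this disk in $F$ its \emph{vanishing surface}. This surface is connected. Since $\sigma_i\kappa=\kappa$ exactly when $\kappa_i=\kappa_{i+1}$, a half twist fixes a coloring if and only if the corresponding class restricts to zero on its vanishing surface.

Divide the strands into five consecutive \emph{blocks} of six. A \emph{block coloring} is one which is constant on each block, and we record it by five numbers. Let $b_1,\dots,b_4$ be the positive crossings of adjacent blocks. Because $t^6=1$, a strand keeps its color when it passes under a whole monochromatic block. So on block colorings:
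\begin{itemize}
\item $b_i$ exchanges the colors of blocks $i$ and $i+1$
\item if a block of color $x$ makes a positive full turn around one adjacent strand of color $x'$, its color becomes $x'+t(x-x')$ and nothing else changes.
\end{itemize}

\subsection{The Cayley trick}\label{subsec:cayley}

The following is a symplectic version of the construction in \cite{KKLL}. Put $n=r+2$ and consider the rank $r$ bundle
\[
E=\mathcal O(30)\oplus\mathcal O(11)\oplus\mathcal O(1)^{r-2}\longrightarrow\PP^n,
\]
with its usual metric and Chern connection $\nabla$. Let $X\to\PP^n$ be the bundle of lines in $E^*$. Write $H$ for the hyperplane class of $\PP^n$ and $\xi=c_1(\mathcal O_X(1))$. Then $c_1(X)=r\xi-36H$, so
\[
c_1(X)-\xi=(r-1)(\xi-H)+(r-37)H.
\]
This class is ample, because $E(-1)$ is globally generated and $r\geq38$. Fix a K\"ahler form $\Omega$ representing it, and set $\Omega_K=\Omega+K\fs$ for $K\geq0$.

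A smooth section $s$ of $E$ defines a section $G(x,\la)=\la(s(x))$ of $\mathcal O_X(1)$. Set
\[
N=s^{-1}(0)\subset\PP^n,\qquad M=G^{-1}(0)\subset X.
\]
If $s$ is transverse to zero then so is $G$, and $N$ and $M$ have dimensions $4$ and $4r$. The fiber of $M\to\PP^n$ is a linear $\PP^{r-2}$ away from $N$ and is all of $\PP^{r-1}$ over $N$.

\begin{definition}\label{def:admissible}
A section $s$ transverse to zero is \emph{admissible} if
\begin{enumerate}
\item $|\bar\bdy G|<|\bdy G|$ along $M$, in the metric of $\Omega_K$, for every $K\geq0$
\item there is an $\fs$-tame almost complex structure $J$ on $\PP^n$ for which $\nabla s$ is complex linear near $N$.
\end{enumerate}
\end{definition}

By (1), $M$ is symplectic for every $\Omega_K$, with normal bundle $\mathcal O_X(1)$ \cite{Don}. Its total Chern class is thus the restriction of $c(X)/(1+\xi)$, and $(M,\Omega|_M)$ is monotone. By (2), $N$ is symplectic. It is nonempty since $c_r(E)\neq0$.

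Let $p:X|_N\to N$ be the projection and $i:X|_N\to M$ the inclusion. The derivative of $s$ identifies the normal space of $X|_N$ in $M$ at $(x,\la)$ with $\ker\la\subset E_x$. Define
\[
\iota=i_*p^*:H^j(N)\to H^{j+2r-2}(M).
\]

\begin{lemma}\label{lem:host}
Let $s$ be admissible. Then $M$ is simply connected, $H^j(M)=H^j(X)$ for $j\leq 2r-3$, and $\iota:H^1(N)\to H^{2r-1}(M)$ is an isomorphism.
\end{lemma}

\begin{proof}
The complement of $X|_N$ in $M$ is a $\PP^{r-2}$-bundle over $\PP^n\setminus N$. Both removed sets have codimension at least three, so $M$ is simply connected.

The space $X\setminus M$ is an affine $\C^{r-1}$-bundle over $\PP^n\setminus N$. Taking compactly supported cohomology gives $H^j(X,M)\cong H^{j-2r+2}(\PP^n,N)$, which vanishes for $j\leq2r-2$. As $X$ has no odd cohomology, $H^{2r-1}(M)$ injects into $H^2(\PP^n,N)$. The latter group is $H^1(N)$, because $H|_N$ has infinite order. Thus $H^{2r-1}(M)$ is free of rank at most $b_1(N)$. Finally, $\ker\la$ has Euler number $(-1)^{r-1}$ on $\PP^{r-1}$, so $p_*i^*\iota=\pm\operatorname{id}$. Hence $\iota$ is split injective, and it is bijective in this degree.
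\end{proof}

\section{Holomorphic curve invariants and cup products}\label{sec:curves}

We write $\GW_A$ for the genus zero three-point Gromov--Witten invariant in the class $A$. It is invariant under deformation of the symplectic form. When the stable maps are regular and have no automorphisms, it is given by integration over their moduli space \cite{FO,McS}.

\begin{definition}\label{def:div}
Let $(M,\omega)$ be monotone. For $A\in H_2(M)$ and degrees $j_1,j_2,j_3$, the values of $\GW_A$ on $H^{j_1}(M)\times H^{j_2}(M)\times H^{j_3}(M)$ generate a cyclic subgroup $d\Z\subset\Q$ with $d\geq0$. Let $\operatorname{div}(M,\omega)$ be the largest $d$ which occurs.
\end{definition}

The maximum exists. If $d\neq0$ then the degrees determine $c_1(A)=\omega(A)$, and by Gromov compactness only finitely many classes of given area contain stable maps. Deformation equivalent monotone manifolds have the same value of $\operatorname{div}$.

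Now let $s$ be admissible. By Lemma \ref{lem:host}, all lines in fibers of $M\to\PP^n$ represent the same class $\ell\in H_2(M)$.

\begin{thm}\label{thm:GW}
If $N$ is connected, there is a surjective homomorphism $\mathcal R:H^{2r}(M)\to H^2(N)$ such that
\[
\GW_\ell(\iota a,\iota b,x)=\int_N a\cup b\cup\mathcal R(x)
\]
for all $a,b\in H^1(N)$ and $x\in H^{2r}(M)$.
\end{thm}

\begin{proof}
We first choose an almost complex structure. Take $J$ as in Definition \ref{def:admissible}. The connection
\[
\nabla'=\nabla-(\nabla s)^{0,1}_J\otimes s^*/|s|^2
\]
is smooth, since the correction vanishes near $N$, and $\nabla's$ is complex linear everywhere. Give $X$ the almost complex structure which is standard on the fibers and equal to $J$ on the horizontal spaces of $\nabla'$. It is tamed by $\Omega_K$ for large $K$. Along $M$ we have
\begin{equation}\label{eq:dG}
dG(\dot x,\dot\la)=\la(\nabla'_{\dot x}s)+\dot\la(s).
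\end{equation}
This is complex linear, so $M$ is an almost complex submanifold. The forms $\Omega_K|_M$ are all symplectic, so we may use this structure to compute $\GW_\ell$.

The projection to $(\PP^n,J)$ is holomorphic and kills $\ell$. Every stable map in the class $\ell$ is therefore a line in a fiber, possibly with constant marked components. The unmarked moduli space is
\[
\calM=\{(x,\Pi)\in\operatorname{Gr}(2,E^*):\ s(x)|_\Pi=0\}.
\]
This is a transverse zero locus of a section of $\Pi^*$. One varies $\Pi$ if $s(x)\neq0$, and one varies $x$ if $s(x)=0$.

These lines are regular. The linearized operator $D_X$ of a line in $X$ is an extension of the standard operators on the restriction of $T\PP^{r-1}$ and on a trivial bundle. So it is surjective, and its kernel is the tangent space to the family of parametrized lines in fibers. It restricts to the operator $D_M$. The quotient $D_\nu$ is a real Cauchy--Riemann operator on a line bundle of degree one over the sphere, so $\ker D_\nu$ has real dimension four \cite[Appendix C]{McS}. The map $\ker D_X\to\ker D_\nu$ is given by \eqref{eq:dG}, and has rank four by the transversality just noted. The snake lemma shows that $D_M$ is surjective.

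Let $f:\calM_1\to\calM$ be the universal line, with evaluation map $\operatorname{ev}$, and put $\Psi=f_*\operatorname{ev}^*$. The three-pointed moduli space maps with degree one to the threefold fiber product of $\calM_1$, so
\[
\GW_\ell(x_1,x_2,x_3)=\int_\calM\Psi(x_1)\Psi(x_2)\Psi(x_3).
\]
Let $\Gamma=\operatorname{Gr}(2,E^*|_N)$, with projection $q:\Gamma\to N$ and inclusion $j:\Gamma\to\calM$. Its normal bundle is the annihilator $\Pi^\perp\subset E$, whose Euler class we call $e$. The map $\operatorname{ev}$ meets $X|_N$ cleanly along $f^{-1}(\Gamma)$. The excess bundle is $\ker\la/\Pi^\perp=(\Pi/\la)^*$, which has degree $-1$ on each line. The clean intersection formula \cite[\S3]{Qui} gives
\[
\Psi(\iota a)=-j_*q^*a\qquad\text{for all }a\in H^*(N).
\]
Therefore
\[
\GW_\ell(\iota a,\iota b,x)=\pm\int_\Gamma q^*(a\cup b)\cup e\cup j^*\Psi(x).
\]
The sign compares two orientations of $\calM$ along the connected set $\Gamma$, so it is a constant. Set $\mathcal R(x)=\pm q_*(e\cup j^*\Psi(x))$. On a fiber of $q$, the class $\pm e$ is dual to the cycle of lines through a point of $\PP^{r-1}$. Two points lie on one line, so $q_*(e^2)=1$. It follows that $\mathcal R\circ\iota=\mp\operatorname{id}$ on $H^2(N)$, and $\mathcal R$ is surjective.
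\end{proof}

\section{Recombination}\label{sec:recombination}

\subsection{A factorization of the full twist}

Let $\kappa$ be the block coloring $(0,0,0,1,1)$. The usual factorization of $\Delta^2$ into half twists fixes no nonconstant coloring. We now show that a few commutators change this.

\begin{prop}\label{prop:factorization}
The full twist in $B_{30}$ is a product, in some order, of six commutators and a number of half twists, such that
\begin{enumerate}
\item the entries of the commutators fix $\kappa$ for every $t$
\item if $t^2-t+1=0$, the $t$-colorings fixed by all the half twists are spanned by $\kappa$ and the constants
\item for the other values of $t$, only the constants are fixed by all the half twists.
\end{enumerate}
\end{prop}

\begin{proof}
Write the full twist of $B_5$ as a product of the standard pure braid generators, and replace each strand by a block. This gives
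\[
\Delta^2=\Delta_{18}^2\cdot A_{14}A_{24}A_{34}A_{15}A_{25}A_{35}\cdot\Delta_{12}^2,
\]
where $A_{ij}$ links blocks $i$ and $j$, and the outer factors are the full twists on the first $18$ and the last $12$ strands. These two are positive words which together involve exactly the letters $\sigma_i$ with $i\neq18$. The colorings fixed by those letters are spanned by $\kappa$ and the constants. So it suffices to write each of the six $A_{ij}$ as a product of half twists and one commutator satisfying (1), in such a way that the half twists all fix $\kappa$ if and only if $t^2-t+1=0$.

A word in the $b_i$ conjugates $A_{ij}$ to $b_1^2$ and takes $\kappa$ to $(0,1,0,0,1)$. Next turn the fourth block around the first strand of the fifth, apply $b_3$, and repeat the turn. These braids commute with $b_1$ and produce $(0,1,1-t,1-t,1)$. Finally apply $b_1b_2$. We have found a braid, independent of $t$, which conjugates $A_{ij}$ to $b_2^2$ and takes $\kappa$ to
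\[
\kappa'=(1-t,\ 0,\ 1,\ 1-t,\ 1).
\]
It remains to treat the pair $(b_2^2,\kappa')$.

Write $b_2^2=RT$, with $R=b_2^2b_1^2$ and $T=b_1^{-2}$. Let $\varphi_1$ turn the third block around the first strand of the fourth. It commutes with $T$. Let $\varphi$ turn the second block around the last strand of the first, and set $\varphi_2=b_2\varphi b_2^{-1}$. The braid $b_2^{-1}Rb_2=b_2b_1^2b_2$ takes the third block around the first twelve strands, so it commutes with $\varphi$. Hence $\varphi_2$ commutes with $R$. By the rules of \S\ref{subsec:colorings},
\[
\varphi_1\kappa'=\varphi_2\kappa'=\kappa'':=(1-t,\ 0,\ t^2-t+1,\ 1-t,\ 1).
\]
Thus $\psi=\varphi_1^{-1}\varphi_2$ fixes $\kappa'$, as does $T$. The commutation relations give $\varphi_2^{-1}RT\varphi_2=R\psi^{-1}T\psi$, and therefore
\[
b_2^2=\big(\varphi_2^{-1}b_2^2\varphi_2\big)\cdot\big(\psi^{-1}T^{-1}\psi T\big).
\]
The second factor is a commutator of the required kind. Since $b_2^2$ is a positive word in $\sigma_7,\dots,\sigma_{17}$ which involves $\sigma_{12}$, the first factor is a product of half twists $\varphi_2^{-1}\sigma_i\varphi_2$. Such a half twist fixes $\kappa'$ exactly when $\sigma_i$ fixes $\kappa''$. This always holds for $i\neq12$, and for $i=12$ it says that $t^2-t+1=0$.
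\end{proof}

\subsection{The untwisted fibration}\label{subsec:untwisted}

Let $x_0,\dots,x_4,u_1,\dots,u_{r-2}$ be homogeneous coordinates on $\PP^n$. Choose general forms $w,y,g$ in $x_0,\dots,x_4$ of degrees $1,5,11$, and set
\[
v=(g,u_1,\dots,u_{r-2}),\qquad f_*=y^6-w^{30},\qquad s_*=(f_*,v).
\]
The curve $Z=\{y=w=v=0\}$ is a smooth complete intersection, with $K_Z=\mathcal O(12)|_Z$. So $L=\mathcal O(1)|_Z$ has degree $55$, and $Z$ has genus
\[
331=6\cdot55+1.
\]
By a \emph{family over $Z$} we mean a collection of smooth sections $a_{ij}$ of $L^{30-5i-j}$. In a local trivialization of $L$ this is a map $z\mapsto Q_z\in\calQ$. Its \emph{critical values} are the points with $Q_z\in\calD$.

Remove an open disk from $Z$, and trivialize $L$ over the remainder $Z^\circ$. Take the $55$th power of the factorization in Proposition \ref{prop:factorization}. Write $Z^\circ$ as a boundary connect sum with one disk for each half twist, one one-holed torus for each commutator, and one further one-holed torus $Y$. Map $Z^\circ$ to the space of monic polynomials $P$ as follows.
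\begin{itemize}
\item On the torus of a commutator, $P_z$ has simple roots and the two generators trace the two entries.
\item On the disk of a half twist, the boundary traces that half twist, and $P_z$ has a multiple root at just one point. Near that point $P_z(w)=((w-w_0)^2-z)P_1(w)$, where $z$ is a holomorphic coordinate and $P_1$ has simple roots different from $w_0$.
\item On $Y$ the map is constant.
\end{itemize}
We take the trivialization of $L$ to be holomorphic near the points with multiple roots. The boundary of $Z^\circ$ traces $\Delta^{110}$, so after a homotopy in a collar it rotates the roots of a fixed polynomial $55$ times. Since $\deg L=55$, this loop is constant in a suitable trivialization of $L$ over the removed disk. We obtain a family $Q_{0,z}=y^6-P_z(w)$ over all of $Z$. Give $L$ a metric for which both trivializations are unitary.

Let $U_0\to Z$ be the resulting fibration with fibers $F_{Q_{0,z}}$. Its total space is a smooth four-manifold with boundary. A singular fiber is obtained from a nearby one by collapsing a vanishing surface. From now on $F$ denotes the fiber over $Y$.

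\begin{lemma}\label{lem:classes}
There are classes $a,b\in H^1(U_0,\bdy U_0)$ whose images in $H^1(F)$ are linearly independent, such that $a\cup b\in H^2(U_0,\bdy U_0)$ is torsion.
\end{lemma}

\begin{proof}
The coloring $\kappa$ is trivial on $\bdy D$. Let $W\subset H^1(F,\bdy F;\C)$ be the plane spanned by the classes which it defines for the two primitive sixth roots of unity. By \eqref{eq:colorings}, $W$ injects into $H^1(F;\C)$. The circle around the last twelve roots lifts to six disjoint circles in $F$. The cocycle $\kappa$ is zero outside this circle and is a coboundary inside it. So $W$ is the part of the span of the duals of the six circles on which $\mu_6$ acts by primitive characters. In particular $W$ is defined over $\Q$, and the cup product vanishes on it.

By Proposition \ref{prop:factorization}, the classes in $W$ are monodromy invariant and vanish on every vanishing surface. They are therefore global sections of the sheaf on $Z$ with stalks $H^1(F_{Q_{0,z}},\bdy F_{Q_{0,z}};\C)$. The corresponding sheaf in degree zero vanishes, so by the Leray spectral sequence these sections extend uniquely to $H^1(U_0,\bdy U_0;\C)$. Let $a,b$ be integral classes spanning the resulting plane.

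The group $\mu_6$ acts on this plane with determinant one, so $a\cup b$ is rationally invariant. The quotient $U_0/\mu_6$ is a disk bundle over $Z$. Hence the invariant part of $H^2(U_0,\bdy U_0;\Q)$ is spanned by the pullback of a Thom class, and is detected on $F$. There $a\cup b$ vanishes.
\end{proof}

We can now choose the auxiliary curves. Let $\T$ be the two-torus, and let $h_F:(F,\bdy F)\to(\T,0)$ represent the pair $(a,b)|_F$.

\begin{lemma}\label{lem:curves}
We can choose $h_F$ with one-dimensional image, together with a four-holed sphere $\Lambda\subset F$ with boundary curves $c_1,c_2,c_3,c_4$, so that
\begin{enumerate}
\item $c_3$ is nonseparating and $h_F$ is constant near it
\item $m:=\det\big((h_F)_*c_1,(h_F)_*c_2\big)$ is nonzero
\item there are vanishing cycles $S,V\subset\Lambda$, where $S$ and $V$ are the band sums of $c_3$ with $c_1$ and with $c_2$ along disjoint arcs.
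\end{enumerate}
\end{lemma}

\begin{proof}
Modulo boundary classes, the Poincar\'e duals of $a|_F$ and $b|_F$ span an isotropic subgroup of rank two. So there is a geometric symplectic basis $\alpha_i,\beta_i$ such that these duals are combinations of $\beta_1$, $\beta_2$ and boundary curves. Take $h_F$ to be constant outside collars of these curves, and to depend only on the normal coordinate in each collar. The images of $\alpha_1$ and $\alpha_2$ in $H_1(\T)$ are independent. Put $c_3=\alpha_3$.

A subsurface of genus two contains nonseparating curves of every winding number. Indeed, the Euclidean algorithm applied to the twist formula gives such a curve of winding number zero in each handle. A band sum of the two has winding number $\pm1$, and twisting a dual curve along it gives all values.

Choose two disjoint subsurfaces of genus two, away from the collars and the first three handles. For $i=1,2$ let $c_i$ be a band sum of $\alpha_i$ with a curve in the $i$th subsurface, keeping $c_1,c_2,c_3$ disjoint. Then (1) and (2) hold, and we can prescribe $\wn(c_1)$ and $\wn(c_2)$ freely. The three curves are independent modulo boundary classes, so their complement is connected. Join the left side of $c_3$ to the left sides of $c_1$ and $c_2$ by disjoint arcs. Let $\Lambda$ be the union of the three left collars and the two bands. With the right choice of winding numbers, the two band sums $S$ and $V$ have winding number zero. They are nonseparating, so Theorem \ref{thm:PS} applies.
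\end{proof}

Note that $S\cdot V=0$, because $\Lambda$ is planar. On the other hand, $(a,b)$ is nonzero on $S$.

\subsection{The recombination construction}

Let $N_*$ and $M_*$ be the varieties associated to $s_*$ as in \S\ref{subsec:cayley}. By Bertini's theorem $s_*$ is transverse to zero away from $Z$. By \eqref{eq:dG}, $M_*$ is singular only along the copy of $Z$ where $\la=(1,0,\dots,0)$. Near this copy we write $\la=(1,\eta)$, so that the equation of $M_*$ is $f_*+\eta\cdot v=0$.

Choose a smooth retraction $\pi$ onto $Z$ of a neighborhood in $\PP^n$, and an isomorphism $\mathcal O(1)\cong\pi^*L$ extending the identity. Using a partition of unity and shrinking the neighborhood, we make both holomorphic over small disks around the critical values. Then $(\pi,y,w,v)$ and $(\pi,y,w,v,\eta)$ identify neighborhoods of $Z$ in $\PP^n$ and in $X$ with neighborhoods of the zero section in sums of powers of $L$. Fix small closed ball bundles $B\subset\PP^n$ and $\wt B\subset X$ of equal radius. Fix also a cutoff function $\chi$, supported in the domain of $\pi$ and equal to $1$ near $B$.

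\begin{construction}\label{con:main}
Let $m_S$ and $m_V$ be meridians in $\calQ\setminus\calD$ with vanishing cycles $S$ and $V$. Let $\gamma,\delta\subset Y$ be simple closed curves meeting once, and let $A=\gamma\times[0,1]$ be an annulus around $\gamma$. For $k\geq1$, define the family $Q_k$ to agree with $Q_0$ outside $A$, and on $A$ to trace the loop
\[
m_S^{2k}\,m_V\,m_S^{-2k}\,m_V^{-1}
\]
in the $[0,1]$ direction. For $k\geq0$, and $\e>0$ small depending on $k$, set
\[
f_k=(1-\chi)f_*+\chi\,Q_{k,\pi(x)}^\e(y,w),\qquad s_k=(f_k,v).
\]
Let $N_k\subset\PP^n$ and $M_k\subset X$ be associated to $s_k$ as in \S\ref{subsec:cayley}.
\end{construction}

Thus $U_k=N_k\cap B$ and $\wt U_k=M_k\cap\wt B$ fiber over $Z$, with fibers $F_{Q_{k,z}}$ and $\wt F_{Q_{k,z}}$. The manifold $U_k$ is obtained from $U_0$ by cutting along $\gamma\times F$ and regluing by
\[
\phi_k=\tau_S^{2k}\tau_V\tau_S^{-2k}\tau_V^{-1}=\tau_{\tau_S^{2k}V}\,\tau_V^{-1}.
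\]

\begin{prop}\label{prop:admissible}
For all sufficiently small $\e>0$, the section $s_k$ is admissible.
\end{prop}

\begin{proof}
Constants below may depend on $k$ but not on $\e$. We have $s_k=s_*+O(\e)$ in $C^1$. Outside the interiors of $B$ and $\wt B$, the holomorphic equations of $N_*$ and $M_*$ are transverse to zero. So there the new equations are uniformly transverse, with antilinear derivative $O(\e)$. Inside $B$ and $\wt B$, over the small disks around the critical values, the equations are holomorphic. They are transverse there because $\bdy_zP_z\neq0$ at the double root.

Cover the rest of $B$ by finitely many holomorphic charts $(z,y,w,v)$, with holomorphic trivializations of $\mathcal O(1)$. In such a chart
\[
f_k=\e^{30}\,\wh Q_x(\hat y,\hat w),\qquad \hat y=\e^{-5}y,\quad \hat w=\e^{-1}w.
\]
Here $\wh Q_x$ is a smooth function of the point $x$, independent of $\e$, with values in a compact subset of $\calQ\setminus\calD$. Put $\rho=1+|\hat y|^{1/5}+|\hat w|$, and note that $\e\rho$ is bounded. We have
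\[
\rho^{-15}|\wh Q|^{1/2}+\rho^{-25}|\bdy_{\hat y}\wh Q|+\rho^{-29}|\bdy_{\hat w}\wh Q|\geq c>0.
\]
For bounded $\rho$ this holds because $\wh Q\notin\calD$. For large $\rho$ it holds because the leading part has an isolated critical point.

Write $df_k=\theta+\theta'$, where
\[
\theta=\e^{25}\,\bdy_{\hat y}\wh Q\,dy+\e^{29}\,\bdy_{\hat w}\wh Q\,dw
\]
is complex linear and $\theta'$ comes from differentiating the coefficients of $\wh Q_x$. Only monomials of weight at most $29$ contribute to $\theta'$, so $|\theta'|\leq C\e(\e\rho)^{29}$. The previous inequality gives $|\theta|+|f_k|^{1/2}\geq c'(\e\rho)^{29}$. Hence
\begin{equation}\label{eq:estimate}
|\theta'|\leq C'\e\big(|\theta|+|f_k|^{1/2}\big).
\end{equation}
On the corresponding part of $M_k\cap\wt B$ we have $|f_k|^{1/2}\leq|\eta|+|v|$ and
\[
dG=(\theta+\eta\cdot dv+v\cdot d\eta)+\theta'.
\]
We conclude that, everywhere on $M_k$, we have $\bdy G\neq0$ and $|\bar\bdy G|\leq C\e|\bdy G|$ in the metric of $\Omega$.

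Passing to $\Omega_K$ leaves the vertical metric and its orthogonal complement unchanged, and multiplies the horizontal metric by a factor uniformly comparable to $1+K$. Since $\bar\bdy G$ vanishes on vertical vectors, the last inequality holds for all $K$ with a uniform constant. This proves condition (1).

For (2), let $D'$ be the complex linear part of $\nabla s_k$, and consider the map
\[
(\nabla s_k,\operatorname{pr}):T\PP^n\to E\oplus\ker D'
\]
near $N_k$, where $\operatorname{pr}$ is the orthogonal projection. We claim that along $N_k$ it is an isomorphism which pulls back multiplication by $i$ to a structure $J$ within $O(\e)$ of the standard one. This is clear in the two regions of the first paragraph. In the remaining region we may divide the first component by $|\theta|$, which does not affect $J$. By \eqref{eq:estimate} with $f_k=0$, the derivative is then within $O(\e)$ of the uniformly surjective complex linear map $(\theta/|\theta|,dv)$. This proves the claim, and in particular transversality. So $J$ is tame near $N_k$, and it extends from a smaller neighborhood to a tame structure on $\PP^n$.
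\end{proof}

As in \cite{MS}, the smooth topology of the total space is insensitive to the twisting.

\begin{thm}\label{thm:smooth}
There is a diffeomorphism $M_0\to M_k$ which commutes up to homotopy with the inclusions into $X$.
\end{thm}

\begin{proof}
By transversality the isotopy class of $M_0$ does not depend on small $\e$, so we may use the same $\e$ for both manifolds.

By \eqref{eq:suspension} we have $\wt S\cdot\wt V=0$. Since $\wt F$ is simply connected of dimension at least six, the Whitney trick separates $\wt S$ from $\wt V$ by an ambient isotopy supported in the interior. The two Dehn twists are therefore isotopic to diffeomorphisms with disjoint supports. So the loop in Construction \ref{con:main} has trivial monodromy in $\pi_0\Diff(\wt F,\bdy\wt F)$. This gives a fiber-preserving diffeomorphism $\wt U_0\to\wt U_k$, equal to the identity away from $A$. On the boundaries of the fibers over $A$ it is given by the trivialization of \S\ref{subsec:milnor}.

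Now apply the formula for $f_k$ to the families $(1-\sigma)Q_0+\sigma Q_k$, for $\sigma\in[0,1]$. For small $\e$ the resulting hypersurfaces are smooth outside the interior of $\wt B$ and transverse to $\bdy\wt B$. The same trivialization identifies their boundaries. By Ehresmann's theorem this identification extends to an isotopy from $M_0\setminus\operatorname{Int}\wt B$ to $M_k\setminus\operatorname{Int}\wt B$. The inner and outer diffeomorphisms agree on the boundary, and we glue them using collars. The outer isotopy extends to a homotopy of maps to $X$ because the fibers of $\wt B$ are convex.
\end{proof}

\subsection{The cup product}

In contrast, the four-manifolds $N_k$ do remember $k$.

\begin{lemma}\label{lem:b1}
The manifold $N_k$ is connected, the restriction $H^1(N_k)\to H^1(F)$ is injective, and $b_1(N_k)\leq2$.
\end{lemma}

\begin{proof}
We may use complex coefficients. The surface $N_*$ is an ample divisor in the smooth threefold $\{v=0\}$, which is a hypersurface in $\PP^4$. By the Lefschetz theorem, $N_*$ is connected and $H^1(N_*)=0$. The set $U_*=N_*\cap B$ is a bundle of cones over $Z$. Letting $\e\to0$ identifies $N_k\setminus\operatorname{Int}B$ with $N_*\setminus\operatorname{Int}B$, preserving $\pi$ on the boundary. Coning off extends this to a map $(N_k,U_k)\to(N_*,U_*)$ which is an isomorphism on relative cohomology. Since $U_k$ is connected, so is $N_k$.

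The fibers of $U_k\to Z$ are connected, and $H^1$ of a singular fiber injects into $H^1$ of a nearby one. By the Leray spectral sequence, the kernel of $H^1(U_k)\to H^1(F)$ is therefore $H^1(Z)=H^1(U_*)$. Suppose $x\in H^1(N_k)$ vanishes on $F$. Then $x|_{U_k}$ comes from a class on $U_*$ whose coboundary in $H^2(N_*,U_*)$ is zero. That class extends to $N_*$, so it is zero. Thus $x$ comes from $H^1(N_k,U_k)=H^1(N_*,U_*)$, hence from $H^1(N_*)$, and $x=0$.

Finally, a class on $N_k$ vanishes on all the vanishing surfaces, which we transport to $F$ along paths avoiding $A$. By \eqref{eq:colorings} and Proposition \ref{prop:factorization}, the classes in $H^1(F;\C)$ with this property form a plane.
\end{proof}

\begin{thm}\label{thm:cup}
For $k\geq1$ there are classes $a_k,b_k\in H^1(N_k)$, with the same restrictions to $F$ as $a,b$, such that
\[
\Big\{\int_{N_k}a_k\cup b_k\cup x\ :\ x\in H^2(N_k)\Big\}=2km\,\Z.
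\]
\end{thm}

\begin{proof}
Represent $(a,b)$ by a smooth map $h:(U_0,\bdy U_0)\to(\T,0)$. Since $H^1(A\times F,A\times\bdy F)=H^1(F,\bdy F)$, we may assume that $h=h_F$ on each fiber over $A$. Choose a regular value $o\in\T$ outside the image of $h_F$. The closed surface $\Theta=h^{-1}(o)$ lies in $U'=U_0\setminus(A\times F)$. By Lemma \ref{lem:classes} its class in $H_2(U_0)$ is torsion.

We construct a homotopy from $h_F$ to $h_F\circ\phi_k$ supported in $\Lambda$. Take a collar of $c_3$ in $\Lambda$ on which $h_F$ is constant and $\phi_k$ is the identity, and collapse it to a marked point. This turns $\Lambda$ into a pair of pants $\wh\Lambda$, to which $h_F$ and $\phi_k$ descend. There $\tau_S\tau_{c_1}^{-1}$ and $\tau_V\tau_{c_2}^{-1}$ push the marked point around $c_1$ and $c_2$ respectively \cite[\S4.2]{FM}, and the boundary twists are central. So $\phi_k$ is the end of an isotopy of $\wh\Lambda$, fixed on the boundary, along which the marked point traces a commutator of $c_1^{\pm2k}$ and $c_2^{\pm1}$.

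Composing this isotopy with $h_F$ gives a homotopy of maps $\Lambda\to\T\setminus\{o\}$. It is stationary on $c_1,c_2,c_4$, and it moves the whole collar of $c_3$ along the image of the commutator. This loop bounds a disk in $\T$. It also bounds a one-holed torus in $\T\setminus\{o\}$, and together the two form a torus of degree $\pm2km$. Hence the disk passes through $o$ algebraically $\pm2km$ times. Insert the disk over the collar, using the normal coordinate and the time as its two parameters. The homotopy becomes stationary on $c_3$. The preimage of $o$ now consists of parallel copies of $c_3$, with total multiplicity $\pm2km$.

Using this homotopy over $A$, the map $h$ on $U'$, and the constant map outside $U_k$, we obtain $h_k:N_k\to\T$. Let $a_k,b_k$ be the classes which it represents. The Poincar\'e dual of $a_k\cup b_k$ is
\[
[h_k^{-1}(o)]=[\Theta]\pm2km\,[\gamma\times c_3].
\]
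Since $S\cdot V=0$, the map $\phi_k$ acts trivially on $H_*(F)$. By the Mayer--Vietoris sequence, the kernel of $H_2(U')\to H_2(U_k)$ is therefore independent of $k$. So $[\Theta]$ is still torsion in $U_k$.

It remains to find a class meeting $\gamma\times c_3$ once. Take a curve in $F$ meeting $c_3$ once. Its homology class is fixed by $\phi_k$, so it is the intersection of a fiber with a $2$-cycle in the mapping torus $U_k|_\delta$. This cycle has intersection number $\pm1$ with $\gamma\times c_3$.
\end{proof}

\section{Applications}\label{sec:applications}

We now assemble the preceding results. Theorem \ref{thm:main} is contained in Theorem \ref{thm:precise}.

\begin{proof}[Proof of Theorem \ref{thm:precise}]
First consider dimension $4r$, with $r\geq38$. By Proposition \ref{prop:admissible} and Lemma \ref{lem:host}, the manifolds $(M_k,\Omega|_{M_k})$ are monotone and simply connected. Pull their forms back to $M=M_0$ by Theorem \ref{thm:smooth}, and call the results $\omega_k$. The symplectic class and the Chern classes of $M_k$ are restrictions of fixed classes on $X$. Hence the $\omega_k$ are cohomologous and have the same Chern classes.

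By Lemma \ref{lem:b1} and Theorem \ref{thm:cup}, the group $H^1(N_k)$ has rank two. Let $\nu_k$ be the index in it of the span of $a_k,b_k$. Then $\nu_k\leq\nu$, where $\nu$ is the index of the span of $a|_F,b|_F$ in its saturation in $H^1(F)$. By Lemma \ref{lem:host} and Theorems \ref{thm:GW} and \ref{thm:cup}, the values of $\GW_\ell$ on
\[
H^{2r-1}(M_k)\times H^{2r-1}(M_k)\times H^{2r}(M_k)
\]
generate $(2km/\nu_k)\Z$. Therefore
\begin{equation}\label{eq:growth}
\operatorname{div}(M,\omega_k)\geq 2k|m|/\nu.
\end{equation}
The left side is finite for each $k$ and $m\neq0$. After passing to a subsequence these numbers are distinct, and no two of the forms are deformation equivalent.

Next, the oriented manifold $M$ has only finitely many homotopy classes of almost complex structures with given Chern classes. Indeed, in degrees at most $4r$ the rational homotopy of $SO(4r)/U(2r)$ has one generator in each of the degrees $2,6,\dots,4r-2$, detected by the odd Chern classes, and one further generator in degree $4r-1$. The cohomology of $M$ in degree $4r-1$ vanishes with all coefficients, so finiteness follows by obstruction theory. After passing to a further subsequence, the $\omega_k$ are homotopic through nondegenerate two-forms.

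In dimension $4r+2$, take the product with the monotone two-sphere. The first two properties persist. For a product almost complex structure, the moduli space in the class $(\ell,0)$ is $\calM\times S^2$ and is regular. Lemma \ref{lem:host} gives $H^{2r-3}(M)=0$, so $H^{2r-1}(M\times S^2)=H^{2r-1}(M)$. The values of $\GW_{(\ell,0)}$ in degrees $(2r-1,2r-1,2r+2)$ thus generate the same group as before. So \eqref{eq:growth} holds for the products, and we conclude in the same way.
\end{proof}

\begin{remark}\label{rem:last}
By Lemmas \ref{lem:host}, \ref{lem:classes} and \ref{lem:b1}, the group $H^{2r-1}(M_0;\Q)$ has dimension two and its cup products vanish. So the hard Lefschetz property fails for every class on $M_0$, and likewise on $M_0\times S^2$. This is the price of keeping the auxiliary cycle $S$ alive. Whether a Fano manifold can carry an exotic monotone form in its anticanonical class is not decided by our argument.
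\end{remark}

\end{document}
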